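\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Exa}[Def]{Example}
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{con}{Conjecture}

\def\IN{\mathbb N}\def\IR{\mathbb R}\def\IC{\mathbb C}
\def\A{\mathcal A}\def\B{\mathcal B}\def\K{\mathcal K}\def\H{\mathcal H}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\S{\mathcal S}
\def\U{\mathcal U}\def\V{\mathcal V}
\def\supp{\operatorname{supp}}\def\rank{\operatorname{rank}}
\def\ox{\otimes}\def\Ga{\Gamma}\def\eps{\varepsilon}

\title{Expanders and the twisted coarse Baum-Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

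\begin{document}

\begin{abstract}
We prove that a metric space with bounded geometry satisfies the twisted coarse Baum-Connes conjecture with ample coefficients if and only if it contains no expander. In particular, the coarse Baum-Connes conjecture holds for every space with bounded geometry and no weakly embedded expander. We also show that the twisted conjecture with arbitrary coefficients passes from the base and the fibers of any bornologous map to its domain, which removes the fibration hypotheses from a theorem of Deng and Guo. For ample coefficients, the base may be any metric space without weakly embedded expanders. As an application, the coarse Baum-Connes conjecture holds for spaces with bounded geometry that coarsely embed into a Banach space with Property (H) or into a Hadamard manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a metric space $X$ with bounded geometry, the coarse Baum-Connes conjecture asserts that the assembly map
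$$\mu:\lim_{d\to\infty}K_*(P_d(X))\to K_*(C^*(X))$$
from the $K$-homology of the Rips complexes to the $K$-theory of the Roe algebra is an isomorphism. Where it holds, it has consequences for the Novikov conjecture and for positive scalar curvature \cite{Roe96}. It fails in general. Certain expanders obstruct surjectivity \cite{HLS02,WY12}, and a counterexample to injectivity has recently been announced \cite{OAI26}.

Yu proved the conjecture for spaces that coarsely embed into Hilbert space \cite{Yu00}, and Wang, Xie, Yu and Zhu extended this to $\ell^p$ \cite{WXYZ}. Arzhantseva and Tessera found spaces and groups that contain no expander and yet do not embed into Hilbert space \cite{AT15,AT19}. The conjecture has been checked for such examples by exploiting their structure as extensions \cite{DWY23,DG24}. Our aim is to show that no such structure is needed: the absence of expanders is enough.

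We work with the twisted conjecture of Deng and Guo \cite{DG24}, in the form given to it by Deng and Toyota \cite{DT25}. Its coefficients are \emph{coarse $X$-algebras} $\Ga\subseteq\ell^\infty(X,\K\ox\A)$, and the choice $\Ga=\ell^\infty(X,\K)$ gives the usual conjecture. The main theorem of \cite{DG24} concerns coarse fibrations $Z\hookrightarrow X\to Y$. These are surjective bornologous maps for which the fibers, and also the preimages of balls of each radius, are uniformly coarsely equivalent to one space $Z$. It states that $X$ satisfies the twisted conjecture if $Y$ and $Z$ do. Permanence under subspaces, unions and relative hyperbolicity is proved in \cite{DT25}, and products are treated in a related framework in \cite{Zha24}.

Our first result drops the fibration structure. Here $\bigsqcup$ denotes the separated disjoint union, in which distinct pieces are at infinite distance.

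\begin{Thm}\label{thm: fibering}
Let $p:X\to Y$ be a bornologous map between metric spaces with bounded geometry. Suppose that $Y$ satisfies the twisted coarse Baum-Connes conjecture with all coefficients. Then $X$ satisfies it if and only if $\bigsqcup_{y\in Y}p^{-1}(y)$ does. This is the case whenever the fibers admit uniform coarse embeddings into a single space with bounded geometry that satisfies the conjecture.
\end{Thm}

One would like to know, beyond this, which spaces satisfy the conjecture. Call $\Ga$ \emph{ample} if it is closed under tensoring with bounded $\K$-valued functions on $X$ (Definition \ref{def: coarse algebra}). The algebras $\ell^\infty(X,\K\ox\A)$ are ample for every $C^*$-algebra $\A$.

An \emph{expander} is a sequence of finite graphs $G_n$ with $|G_n|\to\infty$, uniformly bounded degrees, and Cheeger constants bounded away from zero. A metric space $X$ \emph{contains an expander} if there are an expander and uniformly Lipschitz injective maps $f_n:G_n\to X$. It \emph{weakly contains an expander} if there are uniformly Lipschitz maps $f_n:G_n\to X$ such that, for each $R$, the preimage of every ball of radius $R$ has $o(|G_n|)$ points, uniformly in the ball. Our main theorem is the following.

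\begin{Thm}\label{thm: main}
For a metric space $X$ with bounded geometry, the following are equivalent:
\begin{itemize}
\item[(1)] $X$ satisfies the twisted coarse Baum-Connes conjecture with all ample coefficients;
\item[(2)] $X$ does not weakly contain an expander;
\item[(3)] $X$ does not contain an expander.
\end{itemize}
In particular, the coarse Baum-Connes conjecture holds for every metric space with bounded geometry that contains no expander.
\end{Thm}

The proof does not embed $X$ into any model space. Instead, we attach to the points of each finite subset of $X$ degree one self-maps of a Euclidean space. These maps vary slowly with the point, and the maps attached to distant points are never small at the same place. They come from a fixed point construction on the simplex of probability measures, and they take the place of the translations $e\mapsto e-f(x)$ supplied by a coarse embedding $f$. We then use finite-dimensional Bott periodicity separately on each finite piece, following an idea from the proof of Yu's theorem in \cite[Chapter 12]{WY20}. The use of slowly varying $K$-theory classes goes back to \cite{CGM93}.

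For ample coefficients, Theorem \ref{thm: main} allows us to drop bounded geometry of the base as well. We write $N_R(y)$ for the closed ball of radius $R$.

\begin{Thm}\label{thm: any base}
Let $Y$ be any metric space that does not weakly contain an expander, for example a Hilbert space. Let $X$ have bounded geometry and let $p:X\to Y$ be bornologous. Then $X$ satisfies the twisted conjecture with all ample coefficients if and only if $\bigsqcup_{y\in p(X)}p^{-1}(N_R(y))$ does for every $R$.
\end{Thm}

In the following two situations, to our knowledge, only injectivity of $\mu$ was known in general \cite{CWY15,SW07}.

\begin{Thm}\label{thm: applications}
The coarse Baum-Connes conjecture holds for every metric space with bounded geometry that coarsely embeds into a Banach space with Property (H) or into a Hadamard manifold.
\end{Thm}

We do not know whether the word ``ample'' can be removed from Theorems \ref{thm: main} and \ref{thm: any base}; see Remark \ref{rem: open}.

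The plan of the paper is as follows. Section 2 recalls twisted Roe algebras and introduces controlled algebras. In Section 3, we restate the twisted conjecture as a vanishing property of controlled algebras and deduce Theorem \ref{thm: fibering}. Section 4 proves Theorem \ref{thm: main}, and Section 5 contains the applications.

\section{Twisted Roe algebras and controlled algebras}

In this section, we fix notation, recall twisted Roe algebras, and prove two cutting-and-pasting lemmas.

Metrics may take the value $\infty$. In Sections 2--4, every metric space $X$ is countable and has bounded geometry: $n_r=\sup_x|N_r(x)|$ is finite for all $r$, where $N_r$ denotes the closed $r$-neighborhood. A set is \emph{$r$-separated} if its distinct points are at distance greater than $r$. A \emph{partial translation} is a partially defined injection $X\to X$ of bounded displacement. We use three consequences of bounded geometry without comment.
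\begin{itemize}
\item $X$ is a finite disjoint union of $r$-separated sets.
\item The set $\{(x,y):d(x,y)\le r\}$ is a finite disjoint union of graphs of partial translations.
\item An $X\times X$ matrix with propagation at most $r$ and entries of norm at most $c$ has norm at most $n_rc$.
\end{itemize}

A $C^*$-algebra is \emph{acyclic} if its $K$-theory vanishes. Let $\H=\ell^2(\IN)$ and $\K=\K(\H)$, and fix a unitary $\theta:\H\ox\H\to\H$. We need the following standard facts; see \cite[Section 2.7]{WY20} and, for (K4), \cite{Exe93}.
\begin{itemize}
\item[(K1)] The closure of an increasing union of acyclic algebras is acyclic.
\item[(K2)] A finite sum of closed ideals is acyclic if the intersection of each non-empty subfamily is acyclic.
\item[(K3)] If $\alpha:C\to B$ is a $*$-homomorphism and $U$ is a partial isometry multiplying $B$ with $U^*U\alpha(\cdot)=\alpha(\cdot)$, then $\alpha$ and $U\alpha(\cdot)U^*$ agree on $K$-theory.
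\item[(K4)] The inclusion of a full hereditary subalgebra induces an isomorphism on $K$-theory.
\item[(K5)] The algebra $B_\infty=\ell^\infty(\IN,B\ox\K)/c_0(\IN,B\ox\K)$ has $K$-theory $\prod K_*(B)/\bigoplus K_*(B)$.
\end{itemize}

\subsection{Coarse algebras}

\begin{Def}\label{def: coarse algebra}
Let $\A\subseteq\cL(V)$ be a $C^*$-algebra. A \emph{coarse $X$-algebra} is a $C^*$-subalgebra $\Ga\subseteq\ell^\infty(X,\K\ox\A)$ such that
\begin{itemize}
\item[(1)] for every $\xi\in\Ga$ and every partial translation $v$, the function $v^*\xi=\xi\circ v$, extended by zero, lies in $\Ga$;
\item[(2)] $\Ga$ is a bimodule over $\ell^\infty(X,\cL(\H))$.
\end{itemize}
It is \emph{ample} if, in addition,
\begin{itemize}
\item[(3)] for all $\xi\in\Ga$ and $k\in\ell^\infty(X,\K)$, the function $x\mapsto\theta(k(x)\ox\xi(x))\theta^*$ lies in $\Ga$.
\end{itemize}
\end{Def}

Condition (2) was added to the definition of \cite{DG24} in \cite{DT25}, where such algebras are called stable. It makes the constructions below independent of choices. The stability axioms of \cite{DT25} also include (3) for constant $k$, which follows from (2). Both papers require the evaluation maps $\Ga\to\K\ox\A$ to be onto. For finite-valued metrics this requirement does not affect the conjecture; see Remark \ref{rem: onto}.

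\begin{Exa}
The algebras $\ell^\infty(X,\K\ox\A)$ and $C_0(X,\K\ox\A)$ are ample. So is the closure of the algebra of bounded functions supported in bounded neighborhoods of a given subspace. For infinite $X$, the closure of the algebra of $\K$-valued functions of uniformly bounded rank is not ample.
\end{Exa}

Let $\IC_\Ga[X]$ be the $*$-algebra of finite propagation operators $T$ on $\ell^2(X)\ox\H\ox V$ such that $x\mapsto T(x,v(x))$ lies in $\Ga$ for every partial translation $v$. Its closure $C^*_\Ga(X)$ is the \emph{twisted Roe algebra}.

More generally, let $\nu:S\to X$ be a map from a countable set. Choose isometries $W_x:\ell^2(\nu^{-1}(x))\ox\H\to\H$, put $W=\bigoplus_xW_x$, and set
$$\IC_\Ga[S]=W^*\IC_\Ga[X]W,\qquad C^*_\Ga(S)=\overline{\IC_\Ga[S]}.$$
By (2), these algebras do not depend on the $W_x$. By (1) and (2), we have:
\begin{itemize}
\item[(M)] every bounded operator on $\ell^2(S)\ox\H$ whose propagation, measured in $X$ through $\nu$, is finite multiplies $\IC_\Ga[S]$.
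\end{itemize}

\subsection{Controlled algebras}

\begin{Def}
Let $H=\bigoplus_{x\in X}\H\ox V_x$, where the $V_x$ are arbitrary Hilbert spaces. A \emph{controlled algebra} over $X$ is a $*$-algebra $\B$ of bounded finite propagation operators on $H$ which is a bimodule over $\ell^\infty(X,\cL(\H))$. Its norm closure is denoted by $B$.

We call $\B$ \emph{ample} if, for every $b\in\B$ and every bounded function $k:X\times X\to\K$, the operator $k*b$ with entries $\theta(k(x,y)\ox b(x,y))\theta^*$ lies in $\B$.
\end{Def}

The restriction of $b\in\B$ to the graph of a partial translation $v$ lies in $\B$, because it is a finite sum of operators $\chi_Cb\chi_{v(C)}$ with $C$ sufficiently separated. Hence, for every family $\U$ of pairwise disjoint subsets of $X$, the contraction
$$\Pi_\U(b)=\sum_{U\in\U}\chi_Ub\chi_U$$
preserves $\B$. Put $\B[\U]=\Pi_\U(\B)$, with closure $B[\U]=\Pi_\U(B)$. We have $\Pi_\U\Pi_\V=\Pi_{\U\wedge\V}$, where $\U\wedge\V$ is the family of pairwise intersections.

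\begin{Def}
A controlled algebra $\B$ is \emph{locally acyclic} if $B[\U]$ is acyclic for every uniformly bounded disjoint family $\U$. The space $X$ has property $(V)$ if $B$ is acyclic for every locally acyclic controlled algebra $\B$ over $X$. It has property $(V_a)$ if this holds for every ample such $\B$.
\end{Def}

Ampleness and local acyclicity pass to $M_n(\B)$, to $C_0(\IR)\odot\B$, and to $\B[\U]$. The last of these may be regarded as an algebra over $X$ or over $\bigsqcup_{U\in\U}U$.

If $p:X\to Y$ is bornologous, then putting $V_y=\bigoplus_{p(x)=y}V_x$ turns $\B$ into a controlled algebra $p_*\B$ over $Y$. It has the same closure $B$, it is ample if $\B$ is, and $(p_*B)[\V]=B[p^{-1}\V]$.

\begin{Lem}\label{lem: union}
Let $\B$ be a controlled algebra over $X$. Then $B$ is acyclic in each of the following cases.
\begin{itemize}
\item[(1)] $X=X_0\cup\dots\cup X_k$, and $\chi_WB\chi_W$ is acyclic whenever $W\subseteq N_R(X_j)$ for some $j$ and $R$.
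\item[(2)] $B[\U]$ is acyclic for every partition $\U$ of $X$ into finite sets.
\end{itemize}
\end{Lem}

\begin{proof}
(1) Let $I_j$ be the closure of $\bigcup_R\chi_{N_R(X_j)}\B\chi_{N_R(X_j)}$. These are ideals with sum $B$. An intersection of closed ideals is their closed product. So $\bigcap_{j\in S}I_j$ is the closure of the increasing union of the algebras $\chi_WB\chi_W$, where $W=\bigcap_{j\in S}N_R(X_j)$. Now apply (K1) and (K2).

(2) A disjoint family of finite sets extends to a partition into finite sets, and its algebra is a direct summand of the algebra of that partition. So $B[\U]$ is acyclic for all such families.

Choose a base point in each class of points at finite mutual distance, and let $\rho(x)$ be the distance from $x$ to its base point. For $j=0,1$, let $X_j$ be the union of the sets $\{n^2\le\rho<(n+1)^2\}$ with $n\equiv j\pmod2$. Suppose $W\subseteq N_R(X_j)$. The relation $d\le r$ generates an equivalence relation on $W$, and its classes form a family $\U_r$ of finite sets. Since $\chi_WB\chi_W$ is the closure of $\bigcup_rB[\U_r]$, part (1) applies.
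\end{proof}

\subsection{A gluing lemma}
The next lemma is close in spirit to Willett's vanishing theorem for approximate ideal structures \cite{Wil21}. Note that the algebras $C_S$ need not be ideals.

\begin{Lem}\label{lem: gluing}
Let $h_0,\dots,h_k$ be positive central multipliers of a $C^*$-algebra $D$ with sum $1$. Put $D_j=\overline{h_jD}$ and $D_S=\bigcap_{j\in S}D_j$. For each non-empty $S\subseteq\{0,\dots,k\}$, let $C_S$ be an acyclic subalgebra of a $C^*$-algebra $C$, with $C_S\subseteq C_{S'}$ whenever $S'\subseteq S$. If a $*$-homomorphism $\Phi:D\to C$ satisfies $\Phi(D_S)\subseteq C_S$ for all $S$, then $\Phi_*=0$.
\end{Lem}

\begin{proof}
Put $D_\emptyset=D$ and $C_\emptyset=C$. For $t\in[0,1]^{k+1}$, let $S(t)=\{j:t_j=1\}$. Let $M(C)$ be the algebra of continuous functions $F:[0,1]^{k+1}\to C$ such that $F(t)\in C_{S(t)}$ for all $t$, and $F(t)=0$ if some $t_j=0$. Define $M(D)$ in the same way.

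Filter $M(C)$ by the ideals of functions that vanish where $|S(t)|>m$. The ideal for $m=0$ is the suspension $\Sigma^{k+1}C$. The successive quotients are $\bigoplus_{|S|=m}\Sigma^{k+1-m}C_S$ for $m\ge1$. Indeed, a function $G$ on the face belonging to $S$ extends to the cube as $G\prod_{j\in S}t_j$. These quotients are acyclic, so $\Sigma^{k+1}C\to M(C)$ is an isomorphism on $K$-theory.

The algebra $M(D)$ is the sum of the ideals $J_j$ of $D_j$-valued functions, since $F=\sum_jh_jF$. If $j\in S$, then scaling the variable $t_j$ by $s\in[0,1]$ contracts $\bigcap_{i\in S}J_i$. Thus $M(D)$ is acyclic by (K2). The composition $\Sigma^{k+1}D\to\Sigma^{k+1}C\to M(C)$ factors through $M(D)$, and the lemma follows.
\end{proof}

\section{The twisted coarse Baum-Connes conjecture and a vanishing criterion}

In this section, we show that the twisted conjecture is equivalent to property $(V)$. This is a coarse counterpart of the description of the Baum-Connes conjecture by weakly contractible algebras \cite{MN06}.

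\subsection{The twisted assembly map}
Let $P_d$ be the set of probability measures on $X$ with rational weights whose support has diameter at most $d$. It is a countable dense subset of the Rips complex $P_d(X)$. Put $P=\bigcup_dP_d$. Fix an enumeration of $X$, and define $\nu:P\to X$ by letting $\nu(z)$ be the first point at which $z$ attains its maximum.

The \emph{$\ell^1$-propagation} of $T\in\IC_\Ga[P_d]$ is $\sup\{\|z-z'\|_1:T(z,z')\ne0\}$. Let $\IC_{L,\Ga}[P_d]$ be the algebra of bounded, uniformly continuous functions $g:[0,\infty)\to\IC_\Ga[P_d]$ such that the propagation of $g(t)$ in $X$ is bounded in $t$, and its $\ell^1$-propagation tends to $0$ as $t\to\infty$. Its closure $C^*_{L,\Ga}(P_d)$ is the twisted localization algebra of \cite{DG24,DT25}. Indeed, the $\ell^1$-metric and the spherical metric agree up to constants at small scales, and on bounded time intervals one may approximate by piecewise linear functions.

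Evaluation at $0$ maps $C^*_{L,\Ga}(P_d)$ onto $C^*_\Ga(P_d)\cong C^*_\Ga(X)$. By (K3), these identifications are compatible on $K$-theory as $d$ varies.

\begin{con}[Twisted coarse Baum-Connes conjecture \cite{DG24}]
For a coarse $X$-algebra $\Ga$, evaluation at zero induces an isomorphism
$$\mu_\Ga:\lim_{d\to\infty}K_*(C^*_{L,\Ga}(P_d))\to K_*(C^*_\Ga(X)).$$
\end{con}

For $\Ga=\ell^\infty(X,\K)$, this is the usual coarse Baum-Connes conjecture \cite{Yu97,WY20}.

\subsection{The vanishing criterion}
Let $\S=(S_i)$ be a disjoint family of subsets of $P_d$. Write $L(\S)$ for the closure of the algebra of all $g\in\IC_{L,\Ga}[P_d]$ with $g(t)=\sum_i\chi_{S_i}g(t)\chi_{S_i}$ for all $t$. Write $L_0(\S)$ for the kernel of evaluation at $0$ on $L(\S)$. We call $S_i$ \emph{star-shaped} about $c_i\in S_i$ if $(1-s)z+sc_i\in S_i$ for all $z\in S_i$ and all rational $s\in[0,1]$. The next lemma is an Eilenberg swindle of the kind introduced in \cite{Yu97}.

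\begin{Lem}\label{lem: swindle}
If every $S_i$ is star-shaped, then $L_0(\S)$ is acyclic.
\end{Lem}

\begin{proof}
Let $S=\bigcup_iS_i$, and put $f_s(z)=(1-s)z+sc_i$ for $z\in S_i$. The support of $f_s(z)$ lies in $\supp z\cup\supp c_i$, a set of diameter at most $d$. For $z,z'\in S_i$, we have
$$\|f_s(z)-f_{s'}(z')\|_1\le\|z-z'\|_1+2|s-s'|.$$
For integers $k,j\ge0$, let $s(k,j)=\min\{1,2k/(j+1)\}$. Increasing $k$ or $j$ by one changes $s(k,j)$ by at most $2/(j+1)$. Choose an injection $\iota:S\times\IN^3\to\IN$, and define isometries of $\ell^2(S)\ox\H$ with mutually orthogonal ranges by
$$V_{k,j}(\delta_z\ox e_m)=\delta_{f_{s(k,j)}(z)}\ox e_{\iota(z,m,k,j)}.$$
For $t\in[j,j+1]$, put $V_k(t)=\cos(\frac\pi2(t-j))V_{k,j}+\sin(\frac\pi2(t-j))V_{k,j+1}$.

Extend $g\in L_0(\S)$ by zero to negative times. For $u\in[0,1]$, set
$$\alpha_u(g)(t)=\sum_{k\ge0}V_k(t)g(t-k-u)V_k(t)^*,\qquad\beta(g)(t)=\sum_{k\ge1}V_k(t)g(t-k)V_k(t)^*.$$
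Suppose first that $g\in\IC_{L,\Ga}[P_d]$. The sums are finite for each $t$, so they lie in $\IC_\Ga[P_d]$ by (M). They are block diagonal, and uniformly continuous in $t$ and $u$. The terms with $2k\ge t+2$ have $\ell^1$-propagation zero. In the other terms, $t-k-u\ge t/2-2$, so their $\ell^1$-propagations tend to zero uniformly as $t\to\infty$. Hence $\alpha_u$ and $\beta$ define endomorphisms of $L_0(\S)$, and $\alpha_0$ is homotopic to $\alpha_1$.

The functions $V_0(t)$ and $U(t)=\sum_kV_{k+1}(t)V_k(t)^*$ are Lipschitz and block diagonal, with $\ell^1$-propagation tending to zero. So they multiply $L_0(\S)$. We have $\beta=U\alpha_1(\cdot)U^*$, and $\alpha_0$ is the orthogonal sum of $V_0(\cdot)V_0^*$ and $\beta$. By (K3), $\mathrm{id}+\beta_*=(\alpha_0)_*=(\alpha_1)_*=\beta_*$. Thus the identity map of $K_*(L_0(\S))$ is zero.
\end{proof}

\begin{Lem}\label{lem: local}
If $\Ga$ is acyclic, then so is $C^*_{L,\Ga}(P_d)$ for every $d$.
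\end{Lem}

\begin{proof}
Partition $X$ into $d$-separated sets $X_0,\dots,X_k$. For a non-empty $S\subseteq\{0,\dots,k\}$ and $0<\eta<1/(k+1)$, let
$$Z(S,\eta)=\{z\in P_d:z(X_j)\ge\eta\text{ for all }j\in S\}.$$
Let $J_S$ be the closure of the set of all $g\in\IC_{L,\Ga}[P_d]$ such that, for some $\eta$, the operator $g(t)$ is supported in $Z(S,\eta)\times Z(S,\eta)$ for all large $t$. The $J_{\{j\}}$ are ideals whose sum is $C^*_{L,\Ga}(P_d)$, and $\bigcap_{j\in S}J_{\{j\}}=J_S$. By (K2), it suffices to show that $J_S$ is acyclic.

The set $Z(S,\eta)$ is the disjoint union of the sets $Z_\tau=\{z\in P_d:z(x)\ge\eta\text{ for all }x\in\tau\}$. Here $\tau$ runs over the simplices consisting of one point of $X_j$ for each $j\in S$. Each $Z_\tau$ is star-shaped about the barycenter of $\tau$, and distinct $Z_\tau$ are at $\ell^1$-distance at least $\eta$. Write $\S_\eta=(Z_\tau)_\tau$, and let $C_\eta$ be the image of $L(\S_\eta)$ under evaluation at $0$.

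Split the simplices $\tau$ into finitely many families, on each of which one can choose vertices $x_\tau\in\tau$ injectively. Choose unitaries $\ell^2(Z_\tau)\ox\H\cong\delta_{x_\tau}\ox\H$. By (M), they identify $C_\eta$ with a finite direct sum of algebras $\chi_{X'}\Ga$ with $X'\subseteq X$. These are direct summands of $\Ga$. So $C_\eta$ is acyclic, and by Lemma \ref{lem: swindle} so is $L(\S_\eta)$.

Finally, $J_S$ is the closure of the increasing union of the algebras $L(\S_\eta)+N$ as $\eta\to0$, where $N=C_0([0,\infty),C^*_\Ga(P_d))$. Both $N$ and $N\cap L(\S_\eta)=C_0([0,\infty),C_\eta)$ are contractible. Hence $L(\S_\eta)+N$ is acyclic, and (K1) finishes the proof.
\end{proof}

\begin{Thm}\label{thm: criterion}
The map $\mu_\Ga$ is an isomorphism for every coarse $X$-algebra $\Ga$ if and only if $X$ has property $(V)$. It is an isomorphism for every ample $\Ga$ if and only if $X$ has property $(V_a)$.
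\end{Thm}

\begin{proof}
Suppose that $X$ has $(V)$, or that $X$ has $(V_a)$ and $\Ga$ is ample. Let
$$\cO=\bigcup_d\{g\in\IC_{L,\Ga}[P_d]:g(0)=0\}.$$
This is a controlled algebra over $X$, with $V_x=\ell^2(\nu^{-1}(x))\ox V\ox\ell^2([0,\infty))$. If $\Ga$ is ample, then so is $\cO$. Indeed, for $T\in\IC_\Ga[X]$ we have $k*(W^*TW)=W'^*(k*T)W'$, where the $W'_x=\theta(1\ox W_x)\theta^*$ are again isometries. Moreover, $k*{}$ does not increase either propagation, and it is bounded on operators of a given propagation.

We claim that $\cO$ is locally acyclic. Let $\U=(U_i)$ be a uniformly bounded disjoint family of non-empty sets, and choose $x_i\in U_i$. Put
$$S_i^R=\{z\in P:\nu(z)\in U_i,\ \supp z\subseteq N_R(x_i)\}\subseteq P_{2R}.$$
Moving $z$ linearly towards $\delta_{x_i}$ either keeps $\nu(z)$ or changes it to $x_i$. So $S_i^R$ is star-shaped about $\delta_{x_i}$. The closure of $\cO[\U]$ is the closure of the increasing union of the algebras $L_0((S_i^R)_i)$, and the claim follows from Lemma \ref{lem: swindle}.

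The closure of $\cO$ is therefore acyclic. It is the limit of the kernels of the surjections $C^*_{L,\Ga}(P_d)\to C^*_\Ga(P_d)$, so $\mu_\Ga$ is an isomorphism.

For the converse, let $\B$ be a locally acyclic controlled algebra on $H$. We shall construct an acyclic coarse $X$-algebra $\Ga$, ample if $\B$ is, such that $B$ is a full corner of $C^*_\Ga(X)$. By Lemma \ref{lem: local} and (K4), surjectivity of $\mu_\Ga$ then forces $B$ to be acyclic.

Let $\A$ be the closure of the union of the algebras $\chi_FB\chi_F$ over finite $F\subseteq X$. Let $\Ga'_R$ consist of the bounded functions $\xi:X\to\A$ such that
$$\xi(x)=\chi_{N_R(x)}\xi(x)\chi_{N_R(x)}\ \text{ for all }x,\qquad\sum_{x\in C}\xi(x)\in B\ \text{ for all $2R$-separated }C\subseteq X.$$
A finite partition of $X$ into $2R$-separated sets $C$ identifies $\Ga'_R$ with $\bigoplus_CB[(N_R(x))_{x\in C}]$, which is acyclic. The algebras $\Ga'_R$ increase with $R$, and $v^*\Ga'_R\subseteq\Ga'_{R+r}$ if $v$ has displacement at most $r$. So $\Ga'=\overline{\bigcup_R\Ga'_R}$ is acyclic and invariant under partial translations. It is a bimodule over $\ell^\infty(X,\cL(\H))$. If $\B$ is ample, then $\Ga'$ is also closed under the operation in Definition \ref{def: coarse algebra}(3).

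Regard $\theta$ as a unitary $\H\ox H\to H$, and define
$$\Ga=\theta^*\Ga'\theta\cap\ell^\infty(X,\K\ox\A).$$
This is a coarse $X$-algebra. It is ample if $\B$ is, because $\theta(\theta\ox1)$ and $\theta(1\ox\theta)$ differ by a unitary of $\H$. Let $e_{11}\in\K$ be a rank one projection. Then $\Ga$ is hereditary in $\theta^*\Ga'\theta$, and it contains the corner $e_{11}\ox\Ga'$. This corner is full, since $e_{11}\ox1$ is equivalent to $1$ in $\cL(\H\ox\H)$. Hence $\Ga$ is acyclic.

The function $e(x)=e_{11}\ox\chi_{\{x\}}$ is a projection multiplying $\Ga$, and hence $C^*_\Ga(X)$. Its range is a copy of $H$. The corner $eC^*_\Ga(X)e$ is the closed span of the operators $\sum_x\chi_{\{x\}}\xi(x)\chi_{\{v(x)\}}$, where $\xi\in\Ga'_R$ and $v$ is a partial translation. These operators lie in $B$, as one sees by splitting the sum over sufficiently separated sets. Every element of $\B$ is a finite sum of such operators. So $eC^*_\Ga(X)e\cong B$.

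To see that the corner is full, write $\xi\in\Ga'_R$ as a finite sum of functions $x\mapsto\chi_{\{v(x)\}}\xi(x)$. Each of them is a translate of a function $\eta\in\Ga'$ with $e(e_{11}\ox\eta)=e_{11}\ox\eta$. Partial translations multiply $C^*_\Ga(X)$, so the ideal generated by the corner contains $e_{11}\ox\Ga'$. It therefore contains $\Ga$, and so equals $C^*_\Ga(X)$.
\end{proof}

\begin{Rem}\label{rem: onto}
If the metric of $X$ is finite-valued, then the evaluation maps of the algebra $\Ga$ just constructed are onto $\K\ox\A$. So the conjecture for all coefficients, or for all ample ones, is unchanged if this condition is imposed.
\end{Rem}

\subsection{Bornologous maps}

\begin{Thm}\label{thm: V fibering}
Let $p:X\to Y$ be bornologous. If $Y$ and $F=\bigsqcup_yp^{-1}(y)$ have property $(V)$, then so does $X$. The same holds for $(V_a)$.
\end{Thm}

\begin{proof}
Let $\B$ be locally acyclic over $X$. It suffices to show that $p_*\B$ is locally acyclic over $Y$. Let $\V$ be a uniformly bounded disjoint family in $Y$. Then $\B'=\B[p^{-1}\V]$ is a locally acyclic controlled algebra over $X'=\bigsqcup_{U\in\V}p^{-1}(U)$, and we must show that $B'$ is acyclic.

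The members of $\V$ have uniformly bounded cardinality. Enumerate each of them, and let $X'_j\subseteq X'$ be the union of the fibers over the $j$-th points. Then $X'$ is the union of finitely many $X'_j$, each isometric to a subspace of $F$.

Given $W\subseteq N_R(X'_j)$, choose a map $q:W\to X'_j\subseteq F$ moving points by at most $R$. Preimages under $q$ of uniformly bounded families are uniformly bounded. So $q_*(\chi_W\B'\chi_W)$ is locally acyclic over $F$, and hence $\chi_WB'\chi_W$ is acyclic. By Lemma \ref{lem: union}(1), $B'$ is acyclic. Every operation used here preserves ampleness.
\end{proof}

\begin{Cor}\label{cor: families}
Let $f_i:X_i\to Z$ be uniformly bornologous maps whose point preimages have uniformly bounded diameter, and assume that $\bigsqcup_iX_i$ has bounded geometry. If $Z$ has $(V)$ or $(V_a)$, then so does $\bigsqcup_iX_i$.
\end{Cor}

\begin{proof}
Apply Theorem \ref{thm: V fibering} to $\bigsqcup_iX_i\to Z$. The space $F$ is a separated union of a uniformly bounded family $\U$. Thus $B=B[\U]$ for every controlled algebra over $F$, and $F$ has $(V)$.
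\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fibering}]
By Theorem \ref{thm: criterion}, we may replace the conjecture by property $(V)$. Sufficiency is then Theorem \ref{thm: V fibering}. Necessity is Corollary \ref{cor: families} applied to the inclusions $p^{-1}(y)\to X$. The last assertion also follows from that corollary.
\end{proof}

\section{Proof of the main theorem}

We prove Theorem \ref{thm: main} in four steps. The first translates the absence of expanders into a statement about probability measures. The second uses this statement to construct the degree one maps described in the introduction. The third derives property $(V_a)$ from these maps. The last shows that an expander destroys $(V_a)$.

\medskip
\noindent{\bf Step 1. Expanders and concentration of measure.}

A finite graph has Cheeger constant at least $\kappa$ if every partition $A\sqcup A'$ of its vertices is crossed by at least $\kappa\min\{|A|,|A'|\}$ edges. In an expander, the distance between two sets of density at least $c>0$ is bounded in terms of $c$.

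A finitely supported probability measure on $X$ is \emph{$L$-concentrated} if any two subsets of its support with measure at least $1/16$ are at distance at most $L$.

Arguments like the following one appear in \cite{Hum17,KLVZ21}.

\begin{Lem}\label{lem: extraction}
Let $G$ be a finite graph with a measure $\omega$ on its vertices, and let $0<c\le\omega(G)/3$. Suppose that every partition of $G$ into two sets of measure at least $c$ is crossed by at least $\kappa|G|$ edges, where $\kappa>0$. Then $G$ has an induced subgraph of measure greater than $\omega(G)-c$ with Cheeger constant at least $\kappa$.
\end{Lem}

\begin{proof}
As long as the current graph has a partition violating the Cheeger bound, delete the part of smaller measure. At each stage, fewer than $\kappa|G|$ edges join the deleted set to its complement. Suppose that the deleted set reaches measure $c$ at some stage. At the first such stage, its complement has measure at least $(\omega(G)-c)/2\ge c$. This contradicts the hypothesis.
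\end{proof}

Measured versions of expanders are studied in \cite{LSZ}. The implication (c)$\Rightarrow$(d) below is a weak form of the results on subgraphs of large girth in \cite{BFK22}; we include a direct proof.

\begin{Lem}\label{lem: concentration}
The following are equivalent:
\begin{itemize}
\item[(a)] $X$ weakly contains an expander;
\item[(b)] for some $L$, there are $L$-concentrated measures on $X$ whose largest atoms tend to $0$;
\item[(c)] $X$ contains an expander;
\item[(d)] $X$ contains an expander with Cheeger constants at least $3$ and girth tending to infinity.
\end{itemize}
\end{Lem}

\begin{proof}
(d)$\Rightarrow$(a) follows from bounded geometry. For (a)$\Rightarrow$(b), push forward the uniform measures.

(b)$\Rightarrow$(c). Let $\omega$ be $L$-concentrated, and let $A,A'$ be disjoint subsets of its support of measure at least $1/8$. Then
\begin{equation}\label{eq: matching}
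\sum_{x\in A,\ y\in A',\ d(x,y)\le L}\min\{\omega(x),\omega(y)\}\ge\frac1{16}.
\end{equation}
Otherwise, removing the lighter point of each pair in the sum would leave two sets of measure greater than $1/16$ at distance greater than $L$.

Let $a$ be the largest number for which $A=\{x:\omega(x)\ge a\}$ has measure at least $1/8$. Let $b$ be the smallest number for which $A'=\{x\in\supp\omega:\omega(x)\le b\}$ has measure at least $1/8$. Then $0<b\le a$. If $b<a$, then \eqref{eq: matching} and $|A|\le1/a$ give $n_Lb/a\ge1/16$. In either case, $a\le16n_Lb$.

The set $F=\{x:b\le\omega(x)\le a\}$ has measure at least $3/4$ and at most $1/b$ points. Join distinct points of $F$ at distance at most $L$. By \eqref{eq: matching}, a partition of $F$ into sets of measure at least $1/8$ is crossed by at least $1/(16a)\ge|F|/(256n_L)$ edges. Lemma \ref{lem: extraction} gives a subgraph of measure at least $5/8$, degree at most $n_L$, and Cheeger constant at least $1/(256n_L)$. Its cardinality tends to infinity as the largest atom tends to zero.

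(c)$\Rightarrow$(d). Let $G$ be a member of an expander in $X$, with $n\ge128$ vertices, degrees at most $\Delta$, and Laplacian $\mathsf L$. By Cheeger's inequality \cite{HLW06}, there is an $m$, the same for all members, such that $M=(1-\mathsf L/2\Delta)^m$ has all its eigenvalues on the orthogonal complement of the constants in $[0,1/128]$. The matrix $M$ is symmetric and stochastic, and $M(x,y)\le1/n+1/128\le1/64$.

Form a random graph on the same vertices by including each pair $\{x,y\}$ independently with probability $64M(x,y)$. Its edges join points at distance at most $m$ in $G$. If both parts of a partition $A\sqcup A'$ have at least $n/4$ points, then the expected number of crossing edges is
$$64\langle1_A,M1_{A'}\rangle\ge64\cdot\frac{127}{128}\cdot\frac{|A||A'|}n\ge8n.$$
By Chernoff's bound, fewer than $4n$ edges cross with probability at most $e^{-n}$. So, with probability at least $1-(2/e)^n$, every such partition is crossed by at least $4n$ edges.

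The expected number of cycles of length at most $\rho$ is at most
$$\sum_{l=3}^\rho64^l\operatorname{tr}M^l\le\sum_{l=3}^\rho64^l(1+n\,128^{-l})\le\rho\,64^\rho+n/4.$$
Thus, for $n$ large compared with $\rho$, some outcome has the above crossing property and at most $n$ such cycles. Delete an edge from each of these cycles. Then apply Lemma \ref{lem: extraction} with the counting measure, $c=n/4$ and $\kappa=3$. We obtain a graph with more than $3n/4$ vertices, girth greater than $\rho$, and Cheeger constant at least $3$. Its degrees and the Lipschitz constant of its inclusion into $X$ are bounded independently of $n$ and $\rho$. Now let $\rho\to\infty$.
\end{proof}

\medskip
\noindent{\bf Step 2. Slowly varying maps of degree one.}

\begin{Lem}\label{lem: degree one}
Suppose that $X$ contains no expander, and let $r,\eps>0$. Then there are $R,M>0$ with the following property. For every finite non-empty $F\subseteq X$, there are an even-dimensional Euclidean space $E$ and continuous maps $\sigma:E\to E$ and $g_x:E\to E$, $x\in F$, such that $\sigma-\mathrm{id}$ is bounded and, for all $e\in E$ and $x,y\in F$,
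\begin{itemize}
\item[(1)] $|g_x(e)|\le M$;
\item[(2)] $|g_x(e)-g_y(e)|\le\eps$ if $d(x,y)\le r$;
\item[(3)] if $|\sigma(e)-g_x(e)|<1$ and $|\sigma(e)-g_y(e)|<1$, then $d(x,y)\le R$.
\end{itemize}
\end{Lem}

\begin{proof}
Put $L=20r/\eps$. By Lemma \ref{lem: concentration}, there is $\delta\in(0,1]$ such that every $L$-concentrated measure has an atom of mass at least $\delta$. Put
$$h=(24/\delta)^{1/2},\qquad L'=hr/\eps,\qquad R=2L',\qquad M=\max\{20,h\}.$$

We claim that for each probability measure $\omega$ on $F$, there is a function $\varphi:F\to[0,M]$ which varies by at most $\eps$ on pairs at distance at most $r$, and satisfies
\begin{equation}\label{eq: scalar}
\sum_{z\in F}\omega(z)|t-\varphi(z)|^2+|t-\varphi(x)|^2+|t-\varphi(y)|^2\ge12
\end{equation}
for all $t\in\IR$ and all $x,y\in F$ with $d(x,y)>R$.

If $\omega$ is not $L$-concentrated, choose sets $A,A'$ of measure at least $1/16$ at distance greater than $L$. Let $\varphi=20\max\{0,1-d(\cdot,A)/L\}$. The sum over $z$ alone is at least $(|t-20|^2+t^2)/16\ge12$.

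Otherwise, choose $z_0$ with $\omega(z_0)\ge\delta$, and let $\varphi=h\max\{0,1-d(\cdot,z_0)/L'\}$. If $d(x,y)>R$, then $\varphi$ vanishes at $x$ or at $y$. So the left side of \eqref{eq: scalar} is at least $\delta|t-h|^2+t^2\ge\delta h^2/2=12$. This proves the claim.

The same function $\varphi$ satisfies \eqref{eq: scalar}, with $6$ in place of $12$, for every measure in the open set $\{\omega':\omega'(z)>\omega(z)/2\text{ for all }z\in\supp\omega\}$. Cover the simplex of probability measures on $F$ by finitely many such sets, with functions $\varphi_1,\dots,\varphi_q$, and choose a subordinate partition of unity $\lambda_1,\dots,\lambda_q$. Repeating a set if necessary, assume that $|F|+q$ is even. Define
$$\phi_\omega(x)=\big(\lambda_\alpha(\omega)^{1/2}\varphi_\alpha(x)\big)_{\alpha=1}^q\in\IR^q.$$
This is continuous in $\omega$, has norm at most $M$, and varies by at most $\eps$ on pairs at distance at most $r$. For all $v\in\IR^q$ and all $x,y\in F$ with $d(x,y)>R$, we have
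\begin{equation}\label{eq: vector}
\sum_{z\in F}\omega(z)|v-\phi_\omega(z)|^2+|v-\phi_\omega(x)|^2+|v-\phi_\omega(y)|^2\ge6.
\end{equation}
Indeed, a coordinate with $\lambda_\alpha(\omega)>0$ contributes at least $6\lambda_\alpha(\omega)$, by the scalar inequality with $t=v_\alpha\lambda_\alpha(\omega)^{-1/2}$.

We now make the measure part of the variable. Let $E=\IR^F\oplus\IR^q$. For $\ell\in\IR^F$, let $\omega_\ell$ be the probability measure with weights proportional to $\max\{0,1+\min\ell-\ell_z\}$. It depends continuously on $\ell$. Define $\Lambda:E\to\IR^F$ and the required maps by
$$\Lambda_z(\ell,v)=\min\{5,|v-\phi_{\omega_\ell}(z)|^2\},\qquad\sigma(\ell,v)=(\ell-\Lambda(\ell,v),v),\qquad g_x(\ell,v)=(0,\phi_{\omega_\ell}(x)).$$
Then $\sigma-\mathrm{id}$ is bounded, and (1) and (2) hold.

Suppose that $e=(\ell,v)$ satisfies the hypothesis of (3). Then $|\ell_z-\Lambda_z|<1$ for all $z$, while $\Lambda_x<1$ and $\Lambda_y<1$. Every $z\in\supp\omega_\ell$ has $\ell_z<\ell_x+1$, so
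$$\Lambda_z<\ell_z+1<\ell_x+2<\Lambda_x+3<4.$$
Hence the left side of \eqref{eq: vector} for $\omega=\omega_\ell$ is less than $4+1+1$. It follows that $d(x,y)\le R$.
\end{proof}

\medskip
\noindent{\bf Step 3. Vanishing of $K$-theory.}

We recall finite-dimensional Bott periodicity in the form that we need. Let $E$ be an even-dimensional Euclidean space, and let $T=E\cup\{\infty\}$. Let $c$ be Clifford multiplication on the spinor space, with $c(e)^2=|e|^2$ and grading $\gamma$. Put $Q=(1-\gamma)/2$ and
$$\beta(e)=\tfrac12\big(1+\cos(2\pi|e|)\gamma+\sin(2\pi|e|)c(e/|e|)\big)\quad\text{if }|e|\le\tfrac12,\qquad\beta(e)=Q\quad\text{if }|e|\ge\tfrac12.$$
Then $\beta$ is projection-valued, it is $\pi$-Lipschitz in every dimension, and $[\beta]-[Q]$ generates $K_0(C_0(E))\cong\mathbb Z$.

There is an asymptotic morphism from $C_0(E)$ to $\K$ inducing an isomorphism on $K_0$ \cite{CH90,ENN93}. By the Choi--Effros theorem, it can be taken completely positive and contractive. Compressing by large finite rank projections, unitalizing, and reflecting $E$ if necessary, we obtain the following statement.
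\begin{itemize}
\item[(Q)] Let $P$ be a projection over $C(T)$ with $P(\infty)=Q$, such that $[P]-[Q]$ generates $K_0(C_0(E))$. Then there are unital completely positive maps $q_l$, $l\in\IN$, from $C(T)$ to matrix algebras, with $\|q_l(ff')-q_l(f)q_l(f')\|\to0$ for all $f,f'$, such that the distance from $q_l(P)$ to the set of projections of rank $1+\rank q_l(Q)$ tends to zero.
\end{itemize}

\begin{Lem}\label{lem: vanishing}
If $X$ contains no expander, then $X$ has property $(V_a)$.
\end{Lem}

\begin{proof}
Let $\B$ be ample and locally acyclic. By Lemma \ref{lem: union}(2), we may assume that $\B$ is block diagonal for a partition $(F_i)$ of $X$ into finite sets. We may also replace $\B$ by $C_0(\IR)\odot\B$ and by matrix algebras. So it suffices to show that each unitary in $1+B$ has trivial class in $K_1(B)$.

Approximating the unitary and its adjoint, we find $u=1+a$ in the same class and $u'=1+a'$, where $a,a'\in\B$ have propagation at most some $r>0$, and
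$$\|u\|,\|u'\|\le2,\qquad\|uu'-1\|,\|u'u-1\|\le\tfrac1{100}.$$
Choose $\eps$ with $3\pi\eps n_r\le1/100$. Lemma \ref{lem: degree one} gives constants $R,M$ and, for each $i$, data $E_i$, $\sigma_i$, $(g_x)_{x\in F_i}$. Let $T_i$, $\beta_i$, $Q_i$ be the objects above for $E_i$, and let $m_i$ be the dimension of its spinor space.

\smallskip
\emph{Twisting by Bott projections.}
Let $k$ be a bounded kernel with $k(x,y)\in M_{m_i}(C(T_i))$ for $x,y\in F_i$, and let $b\in\B$. The matrix $k\cdot b$ with entries $k(x,y)\ox b(x,y)$ is an element of
$$\prod_iM_{m_i}(C(T_i))\ox\cL(\chi_{F_i}H).$$
Let $C$ be the closed span of these elements. It is a $C^*$-algebra. Indeed, if $b$ and $b'$ are supported on graphs of partial translations, then $(k\cdot b)(k'\cdot b')=k''\cdot bb'$ for a bounded kernel $k''$.

For $x\in F_i$ and $t\in[0,1]$, put
$$P^t_x=\beta_i\circ(\sigma_i-tg_x)\in M_{m_i}(C(T_i)).$$
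This equals $Q_i$ near $\infty$, since $\sigma_i$ is proper and $g_x$ is bounded. Let $P^t$ and $Q$ be the diagonal projections with entries $P^t_x$ and $Q_i$. For $P=P^t$ or $P=Q$, define
$$u_P=1+P(1\ox a)P,\qquad u'_P=1+P(1\ox a')P.$$
These elements lie in $1+C$ and have norm at most $2$.

By Lemma \ref{lem: degree one}(2) and the choice of $\eps$, the commutators of $P$ with $1\ox a$ and $1\ox a'$ have norm at most $1/100$. Suppressing $1\ox{}$ from the notation, we have
$$u_Pu'_P-1=P(uu'-1)P-Pa(1-P)a'P.$$
This has norm at most $1/25$, and the same holds for $u'_Pu_P-1$. Thus $u_P$ and $u'_P$ are invertible, with inverses of norm at most $2.1$. By Lemma \ref{lem: degree one}(1), the path $t\mapsto u_{P^t}$ is norm continuous. The element
$$w=1+(u_{P^1}-u_Q)u'_Q$$
is within $1/100$ of $u_{P^1}u'_Q$. It is therefore invertible, and
\begin{equation}\label{eq: class of w}
[w]=[u_{P^1}]-[u_Q]=[u_{P^0}]-[u_Q].
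\end{equation}
This identity holds in $K_1(C')$ for every $C^*$-subalgebra $C'\subseteq C$ containing all the elements $u_P-1$ and $u'_P-1$.

\smallskip
\emph{The support of $w$.}
For $x\in F_i$, let $O_x=\{e\in E_i:|\sigma_i(e)-g_x(e)|<1\}$. Let $O_{i,\infty}\subseteq T_i$ consist of $\infty$ and of the points $e$ with $|\sigma_i(e)-g_x(e)|>1/2$ for all $x\in F_i$. These open sets cover $T_i$, and $w=1$ on $O_{i,\infty}$.

Suppose that $e\in O_x$. By Lemma \ref{lem: degree one}(3), $P^1_y(e)=Q_i$ unless $y\in N_R(x)$. The entries of $u_{P^1}-u_Q$ are $(P^1_yP^1_z-Q_i)\ox a(y,z)$. Hence $w(e)-1$ is supported in $N_{R+2r}(x)\times N_{R+2r}(x)$.

Partition $X$ into $(2R+4r)$-separated sets $X_0,\dots,X_k$, and let $\U_j=(N_{R+2r}(x))_{x\in X_j}$. On each $T_i$, choose a partition of unity indexed by $j=0,\dots,k$ and subordinate to the sets $O_{i,\infty}\cup\bigcup_{x\in X_j\cap F_i}O_x$. Together, these give positive central multipliers $h_0,\dots,h_k$ of $C$ with sum $1$.

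Let $D\subseteq C$ be the $C^*$-algebra generated by the elements $f(h_0,\dots,h_k)(w-1)$, with $f$ a polynomial. At every point $e$ with $h_j(e)\ne0$, all these generators are block diagonal for $\U_j$. Consequently,
\begin{equation}\label{eq: block}
\Pi_{\U_j}(d)=d\qquad\text{for all }d\in D_j=\overline{h_jD}.
\end{equation}
Let $C'$ be the separable $C^*$-algebra generated by $D$ and all the $u_P-1$ and $u'_P-1$.

\smallskip
\emph{Quantization.}
For $x\in F_i$, the projection $P^0_x=\beta_i\circ\sigma_i$ does not depend on $x$. Since $\sigma_i$ is properly homotopic to the identity, $[\beta_i\circ\sigma_i]-[Q_i]$ is a generator. Let $(q_{i,l})_l$ be given by (Q) for this projection.

Given a sequence $\mathbf l=(l_i)$, apply $q_{i,l_i}\ox\mathrm{id}$ to the $i$-th component of an element of $C$. Embed the resulting matrix algebra as a corner of $\K$, and conjugate by $\theta$. This defines a contractive, $*$-preserving linear map $\Phi_{\mathbf l}$ on $C$ which commutes with every $\Pi_\U$. It sends $k\cdot b$ to $k'*b$, where $k'(x,y)=q_{i,l_i}(k(x,y))$ for $x,y\in F_i$. As $\B$ is ample, $\Phi_{\mathbf l}$ takes values in $B$.

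For fixed $i$, the $i$-th component of $\Phi_{\mathbf l}$ is asymptotically multiplicative as $l_i\to\infty$. Fix a dense sequence in $C'$. For each $n$, we choose the $l_i$ separately for each $i$, and obtain a map $\Phi_n=\Phi_{\mathbf l}$ with two properties.
\begin{itemize}
\item It is multiplicative up to $1/n$ on the first $n$ terms of the dense sequence.
\item For every $i$, the matrix $q_{i,l_i}(\beta_i\circ\sigma_i)$ is within $1/n$ of a projection $p_{i,n}$ of rank $1+\rank p'_{i,n}$, where $p'_{i,n}=q_{i,l_i}(Q_i)$.
\end{itemize}
The maps $\Phi_n$ define a $*$-homomorphism $\Phi:C'\to B_\infty$.

By \eqref{eq: block}, $\Phi$ maps $\bigcap_{j\in S}D_j$ into $B[\bigwedge_{j\in S}\U_j]_\infty$. This algebra is acyclic, by local acyclicity and (K5). Lemma \ref{lem: gluing} therefore gives $\Phi_*[w]=0$.

We now compute the same class using \eqref{eq: class of w}. Let $p\in\ell^\infty(X,\K)$ be a projection that is constant on each $F_i$. Then $\rho_p(b)=\theta(p\ox b)\theta^*$ is an endomorphism of $B$. By (K3), $(\rho_p)_*$ depends only on the ranks of $p$ on the sets $F_i$, and it is the identity when all these ranks are one. It is also additive in $p$.

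Let $p_n$ and $p'_n$ take the values $p_{i,n}$ and $p'_{i,n}$ on $F_i$. Then $(\rho_{p_n})_*-(\rho_{p'_n})_*=\mathrm{id}$, and
$$\|\Phi_n(u_{P^0}-1)-\rho_{p_n}(a)\|\le3/n,\qquad\Phi_n(u_Q-1)=\rho_{p'_n}(a).$$
So $\Phi_*[w]$ is the class of the constant sequence $([u])_n$ in $\prod K_1(B)/\bigoplus K_1(B)$. Since this class is zero, $[u]=0$.
\end{proof}

\medskip
\noindent{\bf Step 4. Expanders obstruct the conjecture.}

We use the following theorem of Willett and Yu \cite[Theorem 1.6]{WY12}. Let $(G_n)$ be an expander whose girth tends to infinity. Give $W=\bigcup_nG_n$ a finite-valued metric that restricts to the path metrics, with $d(G_m,G_n)\to\infty$ as $m+n\to\infty$, $m\ne n$. Then the coarse assembly map of $W$ is not surjective.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Conditions (2) and (3) are equivalent by Lemma \ref{lem: concentration}. Condition (3) implies (1) by Lemma \ref{lem: vanishing} and Theorem \ref{thm: criterion}.

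Suppose that (1) holds, so that $X$ has $(V_a)$, and that $X$ contains an expander. By Lemma \ref{lem: concentration}, it contains an expander $(G_n)$ with girth tending to infinity. By Corollary \ref{cor: families}, the separated union $\bigsqcup_nG_n$ has $(V_a)$.

Let $W$ be as above. The map $W\to\IN$ sending $G_n$ to $n$ is bornologous, and its fibers are the $G_n$. The space $\IN$ contains no expander, so it has $(V_a)$ by Lemma \ref{lem: vanishing}. Theorem \ref{thm: V fibering} now shows that $W$ has $(V_a)$. By Theorem \ref{thm: criterion} with $\Ga=\ell^\infty(W,\K)$, the coarse assembly map of $W$ is an isomorphism. This contradicts the theorem of Willett and Yu.
\end{proof}

\section{Applications and remarks}

We begin with the fibering theorem over an arbitrary base.

\begin{proof}[Proof of Theorem \ref{thm: any base}]
Necessity follows from Theorem \ref{thm: criterion} and Corollary \ref{cor: families}.

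For sufficiency, suppose that $X$ fails the conjecture. By Theorem \ref{thm: main}, it contains an expander $f_n:G_n\to X$. The maps $p\circ f_n$ are uniformly Lipschitz, and $Y$ does not weakly contain an expander. So, after passing to a subsequence, there are $R,c>0$ and $y_n\in p(X)$ such that $A_n=(p\circ f_n)^{-1}(N_R(y_n))$ has density at least $c$ in $G_n$.

Subsets of $G_n$ of density at least $c/16$ are at uniformly bounded distance from each other. Hence the uniform measures on $f_n(A_n)\subseteq p^{-1}(N_R(y_n))$ are $L$-concentrated for a single $L$, and their atoms tend to zero. By Lemma \ref{lem: concentration}, the space $\bigsqcup_yp^{-1}(N_R(y))$ contains an expander. By Theorem \ref{thm: main}, it fails the conjecture.
\end{proof}

Recall from \cite{KY12} that a real Banach space has \emph{Property (H)} if it has increasing finite-dimensional subspaces $V_m$ with dense union, together with the following data. There are increasing finite-dimensional subspaces $W_m$ of a Hilbert space, and a uniformly continuous map $\psi$ from the unit sphere of $\bigcup_mV_m$ to that of $\bigcup_mW_m$ which restricts to a homeomorphism between the unit spheres of $V_m$ and $W_m$ for every $m$.

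The next lemma is essentially known. For Property (H), we adapt the degree argument of \cite{BGL26}, which treats coarse embeddings of expanders. For Hadamard manifolds, the argument is the classical one with barycenters.

\begin{Lem}\label{lem: targets}
Banach spaces with Property (H) and Hadamard manifolds do not weakly contain expanders.
\end{Lem}

\begin{proof}
Let $f_n:G_n\to Y$ be uniformly Lipschitz maps from an expander. We use the Poincar\'e inequality. It gives a constant $K$ such that every Hilbert space valued function on $G_n$ with mean zero, varying by at most $\eta$ along edges, has mean square norm at most $K\eta^2$.

Let $Y$ be a Hadamard manifold, and let $b_n$ be the barycenter of $f_n$. The functions $\exp_{b_n}^{-1}\circ f_n$ are uniformly Lipschitz and have mean zero, and their norms are $d(b_n,f_n(\cdot))$. So a ball of fixed radius about $b_n$ contains the images of half of the vertices.

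Now let $Y$ have Property (H). After a bounded perturbation, each $f_n$ takes values in some $V_m$. The map $\Psi(v)=\min\{1,\|v\|\}\psi(v/\|v\|)$, with $\Psi(0)=0$, is uniformly continuous. For $\delta>0$, consider
$$V_m\to W_m,\qquad v\mapsto\frac1{|G_n|}\sum_{x\in G_n}\Psi\big(\delta(v-f_n(x))\big).$$
On large spheres, this map is close to $\psi(v/\|v\|)$, which has non-zero degree. So it has a zero $v_n$. If $\delta$ is small enough, independently of $n$, then the Poincar\'e inequality shows that $x\mapsto\Psi(\delta(v_n-f_n(x)))$ has mean square norm less than $1/2$. Hence $\|v_n-f_n(x)\|<1/\delta$ for at least half of the vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: applications}]
Suppose that a space with bounded geometry contains an expander and coarsely embeds into $Y$. Then $Y$ weakly contains that expander. So the result follows from Lemma \ref{lem: targets} and Theorem \ref{thm: main}.
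\end{proof}

We also record two consequences for groups, equipped with proper left-invariant metrics.

\begin{Cor}
Let $G$ be a countable group.
\begin{itemize}
\item[(1)] Suppose that $G$ acts isometrically on a metric space $Y$ that does not weakly contain an expander, and let $y\in Y$. If none of the sets $\{g\in G:d(gy,y)\le R\}$ contains an expander, then the coarse Baum-Connes conjecture holds for $G$.
\item[(2)] If $G$ contains no expander and has a finite classifying space, then the Novikov conjecture holds for $G$.
\end{itemize}
\end{Cor}

\begin{proof}
For (1), consider the orbit map. The preimages of the balls $N_R(gy)$ are left translates of the set in the statement. So Theorem \ref{thm: main}, Corollary \ref{cor: families} and Theorem \ref{thm: any base} give the result. Part (2) follows from Theorem \ref{thm: main} and the descent principle \cite[Chapter 8]{Roe96}.
\end{proof}

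\begin{Rem}
The hypotheses on coefficients and on the base cannot be dropped. Let $W$ be the space in Step 4. The product $W\times\IN$ satisfies the usual coarse Baum-Connes conjecture, because both sides vanish, but it contains an expander. So coefficients are needed in condition (1) of Theorem \ref{thm: main}. The inclusion $W\to W\times\IN$ shows that they are also needed in the hypothesis on $Y$ in Theorem \ref{thm: fibering}. Among bases with bounded geometry, the hypothesis on $Y$ in Theorem \ref{thm: any base} is necessary, as the identity map shows.
\end{Rem}

\begin{Rem}\label{rem: open}
By Theorem \ref{thm: main}, a space that satisfies the twisted conjecture with \emph{all} coefficients contains no expander. We have proved the converse only for ample coefficients. Ampleness is needed in Step 3 because the sizes of the matrices produced by $\Phi_n$ grow with $i$. The argument therefore does not cover the algebra of functions of uniformly bounded rank, which corresponds to the uniform Roe algebra. Theorem \ref{thm: fibering} does apply to such coefficients. We leave open whether the absence of expanders suffices for them.
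\end{Rem}

\end{document}
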